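\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calV}{\mathcal V}
\newcommand{\calE}{\mathcal E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\renewcommand{\thepart}{\Roman{part}}

\begin{document}

\title{The Topological Types of Minimal Surfaces with Embedded Planar Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

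\begin{abstract}
We determine all pairs $(M,n)$ for which the closed surface $M$, orientable or not, admits a complete minimal immersion into $\R^3$ with $n$ punctures, each an embedded planar end. Apart from the plane, there are at least three ends. Three ends occur precisely when the Euler characteristic of $M$ is odd. Every $n\ge4$ occurs on every $M$, except for five or seven ends on the sphere and four ends on the projective plane.

The main construction uses the spinor representation to insert any number of catenoidal necks at a point where two sheets of a surface touch, while keeping every end planar. As an application, on each closed surface of odd Euler characteristic the functional $W=\int H^2\,dA$ attains its infimum over immersions into $\R^3$, and the minimum is $12\pi$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M$ be a closed connected surface. A \emph{planar-ended immersion of $M$ with $n$ ends} is a complete minimal immersion $X:M\setminus\{p_1,\dots,p_n\}\to\R^3$ of finite total curvature, all of whose ends are embedded and planar. Branch points are not allowed. An inversion turns $X$ into a smooth immersion of $M$ which is critical for $W=\int H^2dA$ and has $W=4\pi n$ \cite{Bryant1,Kusner1}. Kusner and Schmitt \cite{KS} developed the spinor representation to study these surfaces, and applied it to spheres, projective planes, tori and Klein bottles. They left higher genus open. In this paper we settle the existence question for every topological type.

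\begin{theorem}\label{main}
A closed connected surface $M$ has a planar-ended immersion with $n$ ends if and only if one of the following holds:
\begin{enumerate}
\item $n=1$ and $M=S^2$;
\item $n=3$ and $\chi(M)$ is odd;
\item $n\ge4$ and $(M,n)$ is not one of $(S^2,5)$, $(S^2,7)$, $(\RP^2,4)$.
\end{enumerate}
\end{theorem}

The earlier results on this question that we know of are these:
\begin{itemize}
\item a sphere can have $n$ ends exactly when $n\notin\{2,3,5,7\}$, by work of Bryant \cite{Bryant1,Bryant2,Bryant3}, Kusner \cite{Kusner2}, Peng and Xiao \cite{PX} and Heller \cite{Heller};
\item a projective plane can have any odd number $n\ge3$ of ends \cite{Kusner2}, and those with three ends are classified \cite{Bryant2,KS};
\item there are tori with four ends \cite{Costa,KS}, and tori with a larger even number of ends are studied in \cite{Shamaev};
\item there is a Klein bottle with four ends, and there is no torus with three \cite{KS}.
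\end{itemize}

\noindent Theorem \ref{main} rests on the first item and on the following results, proved below:
\begin{itemize}
\item three ends force $\chi(M)$ to be odd (Theorem \ref{three}); this confirms the conjecture of \cite{KS} on Klein bottles, and the expectation stated there for orientable surfaces of every genus;
\item planar-ended spheres and projective planes have unobstructed deformations, and their moduli spaces have dimension $2n-4$ (Theorem \ref{smooth} and Corollary \ref{dimension}); for spheres this dimension was computed in \cite{KS} for even $n\le14$;
\item any number of handles can be added at a suitable self-tangency, or along a bitangent plane (Theorem \ref{handles}), and the required tangencies exist (Theorems \ref{spherecontacts} and \ref{oddRP});
\item a projective plane can have any number $n\ge6$ of ends, but cannot have four (Theorems \ref{evenRP} and \ref{fourRP}).
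\end{itemize}

An immersed closed surface of odd Euler characteristic has a triple point, and hence $W\ge12\pi$. Kusner \cite{Kusner1,Kusner2} and Bryant \cite{Bryant2} showed that the bound is attained on $\RP^2$. Case (2) of Theorem \ref{main} gives the same conclusion in general.

\begin{corollary}\label{willmore}
If $\chi(M)$ is odd, the minimum of $W$ over all immersions $M\to\R^3$ exists and equals $12\pi$.
\end{corollary}

The first part of the paper treats the obstruction for $n\le3$. The idea of counting triple points is taken from a remark in \cite{KS}. It is combined here with the fact that the normals at the ends span $\R^3$. That fact is known, at least in genus zero, from work of Hirsch, Kusner and M\"ader-Baumdicker \cite{HKM}; we give a short proof for all $M$.

The second part contains the gluing construction. Joining tangent surfaces by a catenoidal neck is a familiar idea \cite{MPP,Yang}. Opening nodes in the Weierstrass data and reducing the periods to balancing equations is the method of Traizet \cite{Traizet}, and Hermite polynomials solve such equations in \cite{TW}. We open the nodes in the spinors, so that conformality is automatic and nonorientable surfaces need no separate treatment. The third part finds the surfaces to which the construction applies, deals with projective planes by means of Bryant's contact curves, and completes the classification.

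\part{Planar Ends and Triple Points}

After fixing notation, we show that the asymptotic planes of a planar-ended surface cannot all be parallel to one line. With three ends, this makes the point at infinity a transverse triple point.

\section{Spinors and embedded planar ends}\label{notation}

For $u,v\in\C^2$ put
\[
\sigma(u,v)=\bigl(u_1v_1-u_2v_2,\ i(u_1v_1+u_2v_2),\ u_1v_2+u_2v_1\bigr),\qquad \sigma(u)=\sigma(u,u).
\]
For $u\ne0$, the map $\sigma(u,\cdot)$ is injective, and its image is the orthogonal complement of the null vector $\sigma(u)$ for the complex bilinear inner product.

We use the following facts from \cite{KS}. An oriented minimal immersion satisfies $dX=\re\sigma(s)$, where $s=(s_1,s_2)$ is a pair of holomorphic spinors with no common zero. A puncture $z=0$ is an embedded planar end if and only if
\begin{equation}\label{end}
s=\bigl(\xi/z+O(z)\bigr)\sqrt{dz},\qquad \xi\in\C^2\setminus\{0\}.
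\end{equation}
The Gauss map is $g=s_2/s_1$. So two normals are equal when the values of $s$ are proportional, and opposite when these values are Hermitian orthogonal. The group $\GL(2,\C)$ acts on $s$, and induces the action of $\C^*\times\SO(3,\C)$ on $\sigma(s)$; the subgroup $\SU(2)$ gives the rotations.

The Hopf differential $\Phi=\det(s,ds)$ vanishes identically only if $X$ is flat. Let $e_1,e_2$ be the standard basis of $\C^2$. If $s=e_1\sqrt{dz}$ at $z=0$, then up to translation and higher order terms
\begin{equation}\label{plus}
X_1+iX_2=\bar z,\qquad X_3=\re(\alpha^+z^2),\qquad \alpha^+=(\Phi/s_1^4)(0).
\end{equation}
If instead $s=e_2\sqrt{dw}$ at $w=0$, then likewise
\begin{equation}\label{minus}
X_1+iX_2=-w,\qquad X_3=\re(\alpha^-w^2),\qquad \alpha^-=-(\Phi/s_2^4)(0).
\end{equation}

Now let $M$ be a sphere or a projective plane. Its orientation cover $\wt M$ consists of two Riemann spheres or of one, and has an antiholomorphic deck transformation $I$. There is an antilinear operator $j$ on spinors, covering $I$, with
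\[
j^2=-1,\qquad (js_1)(js_2)=-\ov{I^*(s_1s_2)}.
\]
For the projective plane, $I(z)=-1/\bar z$ and $j(f\sqrt{dz})=iz^{-1}\ov{f(-1/\bar z)}\sqrt{dz}$. For the sphere, define $j$ on one sheet by the second equation and on the other by the first. Then
\[
\calJ s=(-js_2,\,js_1)
\]
is an antilinear involution which commutes with $\SU(2)$ and satisfies $\sigma(\calJ s)=\ov{I^*\sigma(s)}$. We call $s$ \emph{real} if $\calJ s=s$. After changing the sign of $j$ if necessary, a given minimal immersion of $M$ is represented on $\wt M$ by a real pair.

\section{The normals at the ends}

\begin{lemma}\label{span}
The limiting normals at the ends of a non-flat planar-ended immersion span $\R^3$.
\end{lemma}

\begin{proof}
Suppose all the asymptotic planes are vertical. The tangential divergence of the vector field $V=(x_1,x_2,-x_3)$ along the surface is
\[
1-(N_1^2+N_2^2-N_3^2)=2N_3^2,
\]
where $N$ is a local unit normal. The field $V$ is invariant under rotation about the vertical axis. So for each end we may assume that it is a graph $x_2=h(x_1,x_3)$, with $h$ bounded and $|\nabla h|=O(r^{-2})$ in polar coordinates $(r,\theta)$. The flux of $V$ across the curve $r=R$ is
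\[
\int_0^{2\pi}(R\cos2\theta+hh_r)\,R\,d\theta+O(R^{-2})=O(R^{-1}).
\]
Since the surface is minimal, the divergence theorem gives $\int N_3^2\,dA=0$. The Gauss map of a minimal surface is open or constant, so the surface is flat.
\end{proof}

\section{Surfaces with three ends}

\begin{theorem}\label{three}
A non-flat planar-ended immersion of $M$ has at least three ends. If it has exactly three, then $\chi(M)$ is odd.
\end{theorem}

\begin{proof}
The first statement follows from Lemma \ref{span}. Suppose $n=3$. The area of the surface in the ball $B_R(y)$, divided by $\pi R^2$, is nondecreasing in $R$ and tends to $3$. If $y$ had three preimages the ratio would be constant, and the monotonicity formula would give $(X-y)\cdot N\equiv0$. Differentiating this shows that $X$ is flat. So $X$ has no triple point.

Invert $X$ about a point not on the surface. The result is an immersion of $M$ with exactly one triple point, the image of infinity, and by Lemma \ref{span} the three sheets there have independent normals. Every sufficiently $C^1$-close immersion then also has exactly one triple point, and we may choose one which is self-transverse. By Banchoff's theorem \cite{Banchoff}, the number of triple points of a self-transverse immersion $M\to\R^3$ is congruent to $\chi(M)$ modulo $2$.
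\end{proof}

A common zero of $s_1$ and $s_2$ would be a point of density at least $3$, and is excluded by the same monotonicity argument. Thus the theorem also covers the branched surfaces arising from the spinor representation in \cite{KS}.

\part{Adding Handles}

In this part, \emph{genus zero} means a sphere or a projective plane. Section \ref{deform} shows that the conditions (\ref{end}) at the ends of such a surface are as independent as the residue theorem allows. They can therefore be restored after a small perturbation. The remaining sections apply this to the perturbation caused by a cluster of small necks.

\section{Deformations of genus zero surfaces}\label{deform}

On the Riemann sphere, a pair of spinors with simple poles at $p_1,\dots,p_n\in\C$ has the form
\[
s=\sum_j\frac{\xi_j}{z-p_j}\sqrt{dz}.
\]
Its constant term at $p_j$ is $\eta_j=\sum_{l\ne j}\xi_l/(p_j-p_l)$, and the residue of $\sigma(s)$ there is $2\sigma(\xi_j,\eta_j)$. We regard $\eta\in\C^{2n}$ as a function of $b=(p_j,\xi_j)\in\C^{3n}$. With
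\[
\Lambda_b(\eta)=\sum_j\sigma(\xi_j,\eta_j),
\]
the residue theorem reads $\Lambda_b(\eta(b))=0$.

\begin{theorem}\label{smooth}
If $b$ represents a non-flat planar-ended sphere, the image of $d\eta$ at $b$ is $\ker\Lambda_b$, which has codimension $3$.
\end{theorem}

\begin{proof}
Since $\eta(b)=0$, the image lies in $\ker\Lambda_b$. The $\xi_j$ span $\C^2$, so $\Lambda_b$ maps onto $\C^3$. It remains to show that the annihilator of the image has dimension at most $3$.

Suppose $\sum_j\det(\upsilon_j,d\eta_j)=0$ with $\upsilon_j\in\C^2$, and put $u=\sum_j\upsilon_j\sqrt{dz}/(z-p_j)$. Varying $\xi_l$ shows that $u$ has no constant term at $p_l$. Let $\hat u_l$ and $\hat s_l$ be the coefficients of $z-p_l$ in $u$ and $s$. Varying $p_l$ gives
\[
\det(\upsilon_l,\hat s_l)-\det(\hat u_l,\xi_l)=0.
\]
The polar part of the quadratic differential $\det(u,ds)-\det(du,s)$ at $p_l$ is twice this quantity divided by $z-p_l$. The differential is therefore holomorphic on the sphere, and so vanishes.

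Define a meromorphic matrix function $A$ by $u=As$ and $u'=As'$. This does not depend on the coordinate. We have just shown that $(\tr A)\Phi=0$, and differentiating $u=As$ gives $A's=0$. So $dA$ is trace-free and annihilates $s$, that is,
\[
dA=\phi\,\det(s,\cdot)\,s
\]
for a meromorphic function $\phi$.

Let $P=\sum[p_j]$. By (\ref{end}), $\Phi$ has at most simple poles at the ends, so $Z=(\Phi)+P$ is an effective divisor of degree $n-4$. Away from the ends, Cramer's rule gives $(A)\ge-Z$. The same holds at an end $z=0$, because there $A$ carries the holomorphic vectors $zs$, $(zs)'/z$ to the holomorphic vectors $zu$, $(zu)'/z$, and the first two have determinant $z\Phi$. Hence $(dA)\ge-2Z$. As $s$ has no zeros and has poles at $P$, we get $(\phi)\ge2P-2Z$. This divisor has degree $8$, so $\phi=0$. Thus $u=As$ for a constant trace-free matrix $A$.
\end{proof}

For a projective plane with $n$ ends, choose one lift of each end to $\wt M$. A real pair $s$ with simple poles is determined by its data $b$ at these lifts, and $\eta$ now denotes its constant terms there. Apply Theorem \ref{smooth} to $\wt M$, which has $2n$ ends. A surjective linear map that commutes with real structures is surjective on real points. Hence the image of $d\eta$ is again $\ker\Lambda_b$, provided we now put $\Lambda_b(\eta)=\re\sum_j\sigma(\xi_j,\eta_j)$. In both cases, $\Lambda_b(\eta)=0$ says that the residues at the ends on a component of $\wt M$ add up to zero.

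Fix a solution $b_0$, a complement $E$ to $\ker\Lambda_{b_0}$, and the projection $\Pi$ onto $\ker\Lambda_{b_0}$ along $E$. For $b$ near $b_0$ the map $\Lambda_b$ is injective on $E$, so
\begin{equation}\label{restore}
\Pi\eta=0\ \text{ and }\ \Lambda_b(\eta)=0\quad\Longrightarrow\quad\eta=0.
\end{equation}

\begin{corollary}\label{dimension}
The moduli space of planar-ended spheres or projective planes with $n\ge3$ ends, modulo similarities, has real dimension $2n-4$ at each of its points.
\end{corollary}

\begin{proof}
By (\ref{restore}), the solutions near $b_0$ are the zeros of the submersion $\Pi\circ\eta$. They form a manifold of real dimension $2n+6$ for the sphere and $2n+3$ for the projective plane. The conformal group of $M$, of dimension $6$ or $3$, acts together with the four-dimensional group $\R^*\times\SU(2)$, and the stabilizers are finite.
\end{proof}

\section{Contacts}\label{contacts}

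\begin{definition}
A \emph{contact} of $X$ is a pair of distinct points $q^+,q^-$ at which $X$ has the same value and the same tangent plane, but different vector-valued second fundamental forms. For a family $X_\lambda$ with $X_0=X$, the \emph{gap} at the contact is
\[
\delta(\lambda)=N\cdot\bigl(X_\lambda(q^+)-X_\lambda(q^-)\bigr),
\]
where $N$ is a unit normal to the common tangent plane. The contact \emph{opens} if $\delta'(0)\ne0$ for some smooth family of planar-ended immersions of the same conformal surface, in which the ends may move.
\end{definition}

\begin{theorem}\label{handles}
Let $X$ be a non-flat planar-ended immersion of a genus zero surface $M_1$ with $n$ ends, and let $k\ge1$.
\begin{enumerate}
\item Suppose $X$ has a contact which opens. Then some surface $M'$ with $\chi(M')=\chi(M_1)-2k$ has a planar-ended immersion with $n$ ends. It is orientable exactly when $M_1$ is a sphere whose oriented normals at $q^+$ and $q^-$ are opposite.
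\item Suppose a plane is tangent to $X$ at two non-umbilic points with distinct images. Then some surface $M'$ with $\chi(M')=\chi(M_1)-2k$ has a planar-ended immersion with $n+1$ ends. It is orientable exactly when $M_1$ is a sphere whose oriented normals at the two points are equal.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this part, and treats the two cases together. In case (1), let $M=M_1$ and $m=1$, and let $X_\lambda$ open the contact. In case (2), let $M=M_1\sqcup M_0$, where $M_0$ is a sphere with one end mapped onto the plane. There are then $m=2$ contacts, each with $q^+\in M_1$ and $q^-\in M_0$. Let $X_\lambda$, $\lambda\in\R^2$, be fixed on $M_1$ and move the plane rigidly so that the two gaps vary independently. In either case the differential $d\delta:\R^m\to\R^m$ of the gaps at $\lambda=0$ is invertible.

Lift the points of each contact to $\wt M$ so that their normals are opposite. In case (2), take both points $q^-$ on the same sheet. After a rotation, there are M\"obius coordinates $z$ and $w$, centered at $q^+$ and $q^-$, in which (\ref{plus}) and (\ref{minus}) hold. The second fundamental forms differ, which means that
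\[
A=\alpha^+-\ov{\alpha^-}\ne0
\]
at each contact. We measure gaps along $N=(0,0,1)$.

We shall insert $k$ necks at the first contact and, in case (2), one neck at the second. The index $i$ runs over all necks. The symbol $\sum_j$ denotes a sum over the necks at the same contact as $i$, and $\sum_j'$ omits $j=i$. Neck $i$ has parameters $x_i,y_i,\tau_i\in\C$, with $\tau_i\ne0$. For small $\rho>0$, remove the disks of radius $\rho^2|\tau_i|$ about $z=\rho x_i$ and $w=\rho y_i$, and glue by
\begin{equation}\label{glue}
(z-\rho x_i)(w-\rho y_i)=-\rho^4\tau_i^2.
\end{equation}
Do the same at the images under $I$. This gives a Riemann surface $\wt M'$ with a free antiholomorphic involution, and $M'$ is the quotient. In both cases $\chi(M')=\chi(M_1)-2k$. The surface $M'$ is orientable exactly when $\wt M'$ is disconnected, and by the choice of lifts this is the condition stated in the theorem.

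\section{Spinors on the surface with necks}

Let $b(\lambda)$ be the data of $X_\lambda$ at the ends. By Theorem \ref{smooth}, there is a real subspace $\Gamma$ of variations of the data on $M_1$ which $d\eta$ maps isomorphically onto $\ker\Lambda_{b(0)}$. Put $\ell=|\log\rho|$ and
\[
\lambda=\rho^2\ell\,\mu,\qquad b=b(\lambda)+\rho^2\sqrt\ell\,\gamma,\qquad \mu\in\R^m,\quad\gamma\in\Gamma.
\]
The unknowns $(x,y,\tau,\mu,\gamma)$ range over a small closed ball $U$, whose center is specified in Section \ref{periods}. On $U$, distinct $x_i$ at the same contact stay more than $4a$ apart for some fixed $a>0$, and so do distinct $y_i$. All estimates are uniform on $U$ as $\rho\to0$.

Let $s_b$ be the real pair on $\wt M$ with simple poles and data $b$. We look for a real pair
\begin{equation}\label{ansatz}
s=s_b+(1+\calJ)\sum_i\Bigl(P_i^+(z/\rho-x_i)\sqrt{dz}+P_i^-(w/\rho-y_i)\sqrt{dw}\Bigr).
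\end{equation}
Here the $P_i^\pm$ belong to the Banach space of bounded holomorphic $\C^2$-valued functions on $|\zeta|>a$ that vanish at infinity. Each term of the sum is a holomorphic pair of spinors on its own sphere outside a small disk, and is taken to be zero on the other spheres. On compact sets away from its contact point it is $O(\rho\|P_i^\pm\|)$.

Write $s=f^+\sqrt{dz}$ near $q^+$ and $s=f^-\sqrt{dw}$ near $q^-$. The functions
\[
R_i^+(\zeta)=f^+(\rho x_i+\rho\zeta)-P_i^+(\zeta),\qquad R_i^-(\zeta)=f^-(\rho y_i+\rho\zeta)-P_i^-(\zeta)
\]
extend holomorphically to $|\zeta|<2a$. We impose the equations
\begin{equation}\label{linear}
P_i^\pm(\zeta)=\pm\frac{\rho\tau_i}{\zeta}\,R_i^\mp\Bigl(-\frac{\rho^2\tau_i^2}{\zeta}\Bigr).
\end{equation}
The right side is a real-affine function of $P=(P_i^\pm)$, whose constant term and linear part both have norm $O(\rho)$. So for small $\rho$ there is a unique solution. It depends continuously on the unknowns, and $\|P\|=O(\rho)$.

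Equation (\ref{linear}) continues $P_i^\pm$ to $|\zeta|>\rho^2|\tau_i|^2/2a$. If $\zeta\zeta'=-\rho^2\tau_i^2$, it gives
\[
\frac{\rho\tau_i}{\zeta}\bigl(R_i^-(\zeta')+P_i^-(\zeta')\bigr)=P_i^+(\zeta)+R_i^+(\zeta).
\]
Under (\ref{glue}) we have $dw=(\rho\tau_i/\zeta)^2dz$, so $\sigma(f^+)\,dz=\sigma(f^-)\,dw$. Thus $\sigma(s)$ is a meromorphic form on $\wt M'$, with $I^*\sigma(s)=\ov{\sigma(s)}$.

Next we estimate $s$. We have $R_i^+=e_1+O(\rho)$ and $R_i^-=e_2+O(\rho)$. Let $f_\lambda^\pm$ be the functions corresponding to $X_\lambda$. By (\ref{linear}), outside the removed disks,
\begin{equation}\label{expand}
\begin{aligned}
f^+&=f_\lambda^++\sum\nolimits_j\frac{\rho^2\tau_j\,(e_2+O(\rho))}{z-\rho x_j}+O(\rho^2\sqrt\ell),\\
f^-&=f_\lambda^--\sum\nolimits_j\frac{\rho^2\tau_j\,(e_1+O(\rho))}{w-\rho y_j}+O(\rho^2\sqrt\ell).
\end{aligned}
\end{equation}
In particular, the first component of $f^+$ and the second component of $f^-$ are close to $1$ on small fixed coordinate disks. Outside these disks and their images under $I$, the pair $s$ is close to that of $X$. Hence $s$ has no zeros. We also obtain
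\begin{equation}\label{centers}
R_i^+(0)=\bigl(1+O(\rho),\ \rho F_i^++O(\rho^2\ell)\bigr),\qquad
R_i^-(0)=\bigl(\rho F_i^-+O(\rho^2\ell),\ 1+O(\rho)\bigr),
\end{equation}
where
\[
F_i^+=\alpha^+x_i+\sum\nolimits_j'\frac{\tau_j}{x_i-x_j},\qquad
F_i^-=\alpha^-y_i-\sum\nolimits_j'\frac{\tau_j}{y_i-y_j}.
\]
Finally, $\eta(b(\lambda))=0$, and the sum in (\ref{ansatz}) is $O(\rho^2)$ near the ends. So the constant terms $\eta$ of $s$ at the ends of $M_1$ satisfy
\begin{equation}\label{eta}
\Pi\eta=\rho^2\sqrt\ell\,\bigl(d\eta(\gamma)+o(1)\bigr).
\end{equation}

\section{The period problem}\label{periods}

\paragraph{\it Step 1: Periods around the necks.}
Let $2\pi i\,r_i$ be the integral of $\sigma(s)$ over the circle $|z-\rho x_i|=a\rho$, and write
\[
r_i=\bigl(r_i^{11}-r_i^{22},\ i(r_i^{11}+r_i^{22}),\ 2r_i^{12}\bigr).
\]
The real period vanishes when $r_i$ is real, that is, when $\im r_i^{12}=0$ and $r_i^{22}+\ov{r_i^{11}}=0$. Only the cross term $2\sigma(R_i^+,P_i^+)$ contributes to the integral, so (\ref{linear}) gives
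\[
r_i=2\rho^2\tau_i\,\sigma\bigl(R_i^+(0),R_i^-(0)\bigr)+O(\rho^4).
\]
By (\ref{centers}),
\begin{equation}\label{Aperiods}
r_i^{12}=\rho^2(\tau_i+o(1)),\qquad r_i^{22}=2\rho^3(\tau_iF_i^++o(1)),\qquad r_i^{11}=2\rho^3(\tau_iF_i^-+o(1)).
\end{equation}

\smallskip
\paragraph{\it Step 2: Periods through the necks.}
Choose a base point on each component of $M$, away from the ends and contacts. Starting from the value of $X_\lambda$ there, integrate $\re\sigma(s)$ to the point $z=\rho x_i+\rho^2\tau_i$, and call the result $X_i^+$. Define $X_i^-$ in the same way at the point $w=\rho y_i-\rho^2\tau_i$. These two points are identified by (\ref{glue}).

We use paths which are fixed outside the coordinate disk. Inside it, they run radially to a circle of radius comparable to $\rho$, then along a path of length $O(\rho)$ to the circle $|z-\rho x_i|=a\rho$, staying at least $a\rho$ from every $\rho x_j$, and then straight towards $\rho x_i$. They can be chosen to depend continuously on the unknowns. Along them,
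\[
\int\frac{|dz|}{|z-\rho x_j|}=O(\ell),\qquad \int\frac{|dz|}{|z-\rho x_j|^2}=O(\rho^{-2}).
\]
Since $f_\lambda^+=e_1+O(|z|+\rho)$ and $\sigma(e_1,e_2)=N$, equation (\ref{expand}) gives
\[
\sigma(f^+)=\sigma(f_\lambda^+)+\sum\nolimits_j\frac{2\rho^2\tau_jN}{z-\rho x_j}
+O\Bigl(\rho^2\sqrt\ell+\sum\nolimits_j\frac{\rho^3}{|z-\rho x_j|}+\sum\nolimits_j\frac{\rho^4}{|z-\rho x_j|^2}\Bigr).
\]
The error integrates to $O(\rho^2\sqrt\ell)$, as does $\sigma(s)-\sigma(s_{b(\lambda)})$ on the fixed part of the path. The integral of $dz/(z-\rho x_j)$ is $-\ell+O(1)$ for $j\ne i$, and $-2\ell+O(1)$ for $j=i$. Put $T_i=\re(\tau_i+\sum_j\tau_j)$. Then
\[
X_i^+=X_\lambda|_{z=\rho x_i}-2\rho^2\ell\,T_iN+O(\rho^2\sqrt\ell),
\]
and in the same way
\[
X_i^-=X_\lambda|_{w=\rho y_i}+2\rho^2\ell\,T_iN+O(\rho^2\sqrt\ell).
\]
Write $X_i^+-X_i^-=(h_i,v_i)\in\C\times\R$. By (\ref{plus}) and (\ref{minus}),
\begin{equation}\label{Bperiods}
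h_i=\rho\,(\bar x_i+y_i+o(1)),\qquad v_i=\rho^2\ell\,\bigl(d\delta_i(\mu)-4T_i+o(1)\bigr),
\end{equation}
where $\delta_i$ is the gap at the contact of neck $i$.

\smallskip
\paragraph{\it Step 3: Solving the equations.}
Let $\calE_\rho$ be the continuous map on $U$ with components
\[
\frac{\Pi\eta}{\rho^2\sqrt\ell},\qquad \frac{\im r_i^{12}}{\rho^2},\qquad \frac{v_i}{\rho^2\ell},\qquad \frac{h_i}{\rho},\qquad \frac{r_i^{22}+\ov{r_i^{11}}}{2\rho^3},\qquad \re\tau_1-1,
\]
where neck $1$ is at the first contact. In case (2), add the component $\rho^{-2}\re\sum_ir_i^{12}$. The domain and target have the same dimension. By (\ref{eta}), (\ref{Aperiods}) and (\ref{Bperiods}), $\calE_\rho$ converges uniformly to the map $\calE_0$ with components
\[
d\eta(\gamma),\qquad\im\tau_i,\qquad d\delta_i(\mu)-4T_i,\qquad\bar x_i+y_i,\qquad\tau_iF_i^++\ov{\tau_iF_i^-},\qquad\re\tau_1-1,
\]
and, in case (2), $\re\sum_i\tau_i$.

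We solve $\calE_0=0$ in stages. First $\gamma=0$, and the $\tau_i$ are real. The third group of equations makes the $\tau_i$ at one contact equal to a common value $\tau$. This value is $1$ at the first contact and $-k$ at the second. The same group then determines $\mu$, because $d\delta$ is invertible. Next $y_i=-\bar x_i$. Each of these stages is an invertible linear system. What remains, at each contact, is
\begin{equation}\label{balance}
Ax_i+\sum\nolimits_j'\frac{2\tau}{x_i-x_j}=0.
\end{equation}
Let $t_i$ be the zeros of the Hermite polynomial whose degree is the number of necks at the contact. They are real and simple, and Hermite's equation gives $\sum_j'(t_i-t_j)^{-1}=t_i$. So $x_i=\sqrt{-2\tau/A}\;t_i$ solves (\ref{balance}). The Jacobian of (\ref{balance}) at this solution is $A$ times the matrix of the positive definite quadratic form
\[
\sum_ic_i^2+\sum_{i<j}\frac{(c_i-c_j)^2}{(t_i-t_j)^2}.
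\]
Thus $\calE_0$ has a nondegenerate zero, which we take as the center of $U$. If $U$ is small, $\calE_0$ has degree $\pm1$ on $U$. Hence $\calE_\rho$ has a zero for every small $\rho$. Fix such a zero.

\smallskip
\paragraph{\it Step 4: The ends are planar.}
All the $r_i$ are now real. So the boundary circles near either lift of $q^+$ have residues $r_i$, and those near either lift of $q^-$ have residues $-r_i$.

In case (2), let $\xi_0,\eta_0$ be the polar and constant terms of $s$ at the end of $M_0$. The residue theorem gives
\[
2\sigma(\xi_0,\eta_0)=\sum_ir_i.
\]
This vector is real and orthogonal to $\sigma(\xi_0)$, so it is normal to a nearly horizontal plane. Its third component is zero by the additional equation. Hence $\sum_ir_i=0$ and $\eta_0=0$.

In both cases, then, the residues of the boundary circles on a component of $\wt M_1$ add up to zero. So $\Lambda_b(\eta)=0$, and (\ref{restore}) gives $\eta=0$. Thus $s$ satisfies (\ref{end}) at every end.

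The form $\re\sigma(s)$ has no periods around the ends or the boundary circles. It is therefore exact on each of the perforated spheres that make up $\wt M'$. The primitive which agrees with $X_\lambda$ at the base points is $I$-invariant. Since $X_i^+=X_i^-$, it matches across every neck. It is a planar-ended immersion of $M'$, and Theorem \ref{handles} is proved.\qed

\part{Classification and Examples}

We first find contacts and bitangent planes on spheres, and then contacts on projective planes with an odd number of ends. Section \ref{even} decides which even numbers of ends occur on the projective plane, and Section \ref{final} assembles the results.

\section{Contacts and bitangent planes on spheres}

One kind of bitangent plane is present on every surface.

\begin{lemma}\label{bitangent}
Near each end of a non-flat planar-ended immersion there are two non-umbilic points with distinct images, the same tangent plane, and the same locally oriented normal.
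\end{lemma}

\begin{proof}
Rotate so that $g=0$ at the end. By (\ref{end}), $g=z^m$ in a suitable coordinate, with $m\ge2$. Let $\epsilon=e^{2\pi i/m}$ and $u=X\cdot N$. The function $u(z)-u(\epsilon z)$ has mean zero on a small circle about $z=0$, so it vanishes at some point $z$ of that circle. The tangent planes at $z$ and $\epsilon z$ then coincide. The images are distinct because the end is embedded, and $dg\ne0$ at both points.
\end{proof}

On a sphere there are no periods, so $\GL(2,\C)$ carries planar-ended immersions to planar-ended immersions.

\begin{theorem}\label{spherecontacts}
The $\GL(2,\C)$-orbit of any non-flat planar-ended sphere contains
\begin{enumerate}
\item a surface with a contact which opens and has opposite normals;
\item a surface tangent to a plane at two non-umbilic points with distinct images and opposite normals;
\item a surface with a contact which opens and has equal normals.
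\end{enumerate}
\end{theorem}

\begin{proof}
For points $q,q'$ put $D_{ab}=\int_{q'}^qs_as_b$. Then
\begin{equation}\label{difference}
X(q)-X(q')=\bigl(\ov{D_{11}}-D_{22},\ 2\re D_{12}\bigr)\in\C\times\R.
\end{equation}
Fix an end $p$ with coordinate $z$, and arrange that $s=(e_1/z+O(z))\sqrt{dz}$ there.

\emph{Proof of (1) and (2).} Choose a non-umbilic point $q'$, not an end, with $s_2(q')\ne0$ and $\int_{q'}^ps_2^2\ne0$. Subtract a multiple of $s_2$ from $s_1$ so that $s_1(q')=0$. Let $q$ be a point near $p$, with coordinate $\zeta$, and replace $s_2$ by $s_2-g(q)s_1$. Now $s(q)$ is a multiple of $e_1$ and $s(q')$ is a multiple of $e_2$, so the normals are vertical and opposite.

Since $g(q)=O(\zeta^2)$, we have $D_{11}=-1/\zeta+O(1)$, while $D_{12}$ and $D_{22}$ are holomorphic at $\zeta=0$ and $D_{22}(0)\ne0$. Also $dD_{12}=-D_{11}\,dg\not\equiv0$. Hence
\[
\iota(\zeta)=\frac{D_{12}^2}{D_{11}D_{22}}
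\]
is a nonconstant holomorphic function vanishing at $\zeta=0$. It takes negative values at arbitrarily small $\zeta$. Choose such a $\zeta$, and multiply $s_1,s_2$ by constants $c_1,c_2$ with $c_1c_2D_{12}=i$. By (\ref{difference}) the two tangent planes now coincide. Moreover
\[
(c_1^2D_{11})(c_2^2D_{22})=-1/\iota>0,
\]
so the two images coincide exactly when $|c_1^2D_{11}|=|c_2^2D_{22}|$. Any other choice of $|c_1/c_2|$ proves (2).

For (1), take the choice for which the images coincide. Before the scaling, the coefficients in (\ref{plus}) and (\ref{minus}) satisfy $\alpha^+=O(\zeta^3)$ at $q$, while $\alpha^-\ne0$ at $q'$ is independent of $\zeta$. The scaling multiplies $|\alpha^+/\alpha^-|$ by
\[
|c_2/c_1|^4=|D_{11}/D_{22}|^2=O(\zeta^{-2}).
\]
So $|\alpha^+|<|\alpha^-|$ for small $\zeta$, and $(q,q')$ is a contact. In the associate family the gap is $2\re(ie^{i\lambda})$, so the contact opens.

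\emph{Proof of (3).} Choose $z$ so that $g=z^m$, and rescale $s$ to keep the normalization at $p$. Take $q=\zeta$ and $q'=\epsilon\zeta$, with $\epsilon=e^{2\pi i/m}$ and $\zeta$ small. The normals are equal, and this is preserved by $\GL(2,\C)$. Up to factors $1+o(1)$,
\[
(D_{11},D_{12},D_{22})=(1-\epsilon^{-1})\Bigl(-\frac1\zeta,\ \frac{\zeta^{m-1}}{m-1},\ \frac{\zeta^{2m-1}}{2m-1}\Bigr).
\]
So the vector $D=\int_{q'}^q\sigma(s)$ has $D\cdot D=4(D_{12}^2-D_{11}D_{22})\ne0$. The group $\C^*\times\SO(3,\C)$ is transitive on such vectors. Move $D$ to $iD_0$ with $0\ne D_0\in\R^3$. Then $X(q)=X(q')$.

By (\ref{plus}), the second fundamental forms agree only if $\Phi/L(s)^4$ takes the same value at $q$ and $q'$, where $L$ is any linear form with $L(s(q))\ne0$. This condition is invariant under $\GL(2,\C)$. It fails for the original pair, where $\Phi/s_1^4=mz^{m+1}(1+o(1))$. So $(q,q')$ is a contact.

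Finally, deform $\sigma(s)$ by $\exp(i\lambda B)$ with $B\in\R\oplus\mathfrak{so}(3,\R)$. The derivative of $X_\lambda(q)-X_\lambda(q')$ is $-BD_0$, which can be any vector in $\R^3$. So the contact opens.
\end{proof}

\section{Projective planes with an odd number of ends}

Let $\calQ\subset\CP^4$ be the quadric which compactifies $\C^3$ by $F\mapsto[1,F,F\cdot F]$. Complex conjugation extends to $\calQ$, with fixed set $S^3=\R^3\cup\{\infty\}$, and M\"obius transformations of $S^3$ extend holomorphically to $\calQ$. A planar-ended immersion of $\RP^2$ with $n$ ends is the same thing as $X=\re F$, where $F:\CP^1\to\C^3$ is a meromorphic null immersion with $2n$ poles, all simple, and
\begin{equation}\label{reality}
F(-1/\bar z)=\ov{F(z)}.
\end{equation}
Such an $F$ completes to an unbranched null curve $G$ of degree $2n$ in $\calQ$ \cite{Bryant3}.

The null curves used in this section have a circle of symmetries, and are those of \cite{Bryant2,Kusner2}. We place the point at infinity so that the surface passes several times through a straight line.

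\begin{theorem}\label{oddRP}
For every odd $n\ge3$ there is a planar-ended projective plane with $n$ ends having a contact which opens.
\end{theorem}

\begin{proof}
Put $a=n-1$ and $c=\sqrt{2n-1}$, so that $a^2+c^2=n^2$. The curve
\[
G=[az^n,\ -az^{-n},\ nz^a,\ nz^{-a},\ c]
\]
is an unbranched null curve in the quadric $G_1G_2+G_3G_4=G_5^2$. One of its stereographic projections is
\[
F=\frac1\Delta\Bigl(\frac a2(z^n-z^{-n}),\ \frac a{2i}(z^n+z^{-n}),\ \frac n{2i}(z^a-z^{-a})\Bigr),\qquad
\Delta=c-\frac n2(z^a+z^{-a}).
\]
This satisfies (\ref{reality}). Its poles are $0$, $\infty$ and the $2a$ zeros of $\Delta$, and all are simple. So $F=X+iY$ gives a projective plane $X$ with $n$ ends.

On the circle $z=e^{i\theta}$, put $\phi=a\theta$. Then $\Delta=c-n\cos\phi$ and
\[
X=(0,0,y),\qquad y=\frac{n\sin\phi}{\Delta},\qquad Y_1+iY_2=-\frac{iae^{in\theta}}{\Delta},\qquad Y_3=0.
\]
The tangent plane is spanned by the vertical axis and $\partial_\theta Y$. The direction of $\partial_\theta Y$ makes the angle
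\[
\psi=\frac{n\phi}a+\arg(c-n\cos\phi+ia\sin\phi)
\]
with the first axis. Using $|c-n\cos\phi+ia\sin\phi|=n-c\cos\phi$, we find
\[
\frac{dy}{d\phi}=-\frac{n(n-c\cos\phi)}{\Delta^2},\qquad \frac{d\psi}{d\phi}=\frac{c\,\Delta}{a(n-c\cos\phi)}.
\]

Let $\phi_0=\arccos(c/n)$. The intervals $(-\phi_0,\phi_0)$ and $(\phi_0,2\pi-\phi_0)$ give disjoint arcs in $\RP^2$. On each, $y$ decreases from $+\infty$ to $-\infty$. On the first, $\Delta<0$ and $\psi$ decreases; on the second, $\Delta>0$ and $\psi$ increases. Regard the angles on the two arcs as functions $\psi_1,\psi_2$ of $y$. Since $\psi_1(-\infty)=\psi(\phi_0)=\psi_2(+\infty)$, the difference $\psi_1-\psi_2$ is positive near $y=+\infty$ and negative near $y=-\infty$. Where it vanishes we obtain points $q,q'$ with the same image and tangent plane. The derivatives $d\psi_1/dy$ and $d\psi_2/dy$ have opposite signs. They are the mixed entries of the two second fundamental forms, so $(q,q')$ is a contact.

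To open it, move $F$ by the flow of the M\"obius vector field $2(x\cdot e)x-(x\cdot x)e$, with $e\in\R^3$. For small times this preserves (\ref{reality}) and the simplicity of the poles. The variation of $X$ is
\[
2(X\cdot e)X-|X|^2e+|Y|^2e-2(Y\cdot e)Y.
\]
The first two terms agree at $q$ and $q'$. So the derivative of the gap is $e\cdot(V(q)-V(q'))$, where $V=|Y|^2N-2(Y\cdot N)Y$ has length $|Y|^2=a^2/\Delta^2$. The identity $(c-\Delta)^2+(y\Delta)^2=n^2$ shows that $\Delta(q)$ and $\Delta(q')$ are the two roots of
\[
(1+y^2)\Delta^2-2c\Delta-a^2=0.
\]
They have opposite signs and nonzero sum. Hence $|V(q)|\ne|V(q')|$, and the contact opens for a suitable $e$.
\end{proof}

\section{Projective planes with an even number of ends}\label{even}

We use the Klein correspondence as presented in \cite[\S\S3--4]{Bryant3}. Given a symplectic form $\beta$ on $\C^4$, the quadric $\calQ$ is the space of contact lines in $\CP^3$, and $\CP^3$ is the space of lines in $\calQ$. Every nonlinear null curve is $G=[f\wedge f']$ for a unique nonlinear contact curve $f$, and both curves are linearly full. The form $\beta$ is determined by $f$ up to scale.

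If $f$ and $G$ have branch orders $r$ and $r'$ at a point, then the linear combinations of the components of $f$ vanish there to the orders
\begin{equation}\label{orders}
0,\quad r+1,\quad r+r'+2,\quad 2r+r'+3.
\end{equation}
For rational curves with total branch orders $R$ and $R'$,
\begin{equation}\label{plucker}
\deg f=3+R+R'/2,\qquad\deg G=4+R+R'.
\end{equation}

Put $d=2n-1$. For polynomials of degree at most $d$, write
\[
h^*(z)=z^d\,\ov{h(-1/\bar z)},\qquad[h_1,h_2]=h_1h_2'-h_1'h_2.
\]
Note that $h^{**}=-h$.

\begin{lemma}\label{kappa}
Suppose the components of $f=(f_0,f_1,f_1^*,f_0^*)$ are linearly independent, and
\begin{equation}\label{contact}
[f_0,f_0^*]=\kappa\,[f_1,f_1^*].
\end{equation}
Then $f$ is a contact curve, and there is a unique antiholomorphic involution of $\calQ$ taking $G(z)$ to $G(-1/\bar z)$. It has a fixed point if and only if $\kappa>0$. In that case it is the standard conjugation, in suitable coordinates.
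\end{lemma}

\begin{proof}
By independence $\kappa\ne0$, and (\ref{contact}) says that $f$ is contact for
\[
\beta=dx_0\wedge dx_3-\kappa\,dx_1\wedge dx_2.
\]
The map $Jx=(\bar x_3,\bar x_2,-\bar x_1,-\bar x_0)$ takes $[f(z)]$ to $[f(-1/\bar z)]$. It therefore preserves the contact structure, and induces the required involution of $\calQ$. This is unique because $G$ is linearly full. The $J$-invariant lines are those spanned by some $x$ and $Jx$, and
\[
\beta(x,Jx)=\kappa(|x_1|^2+|x_2|^2)-(|x_0|^2+|x_3|^2).
\]
So an invariant contact line exists exactly when $\kappa>0$. As $J$ has no fixed point in $\CP^3$, the quadric $\calQ$ contains no real line. A real quadric in $\RP^4$ which has points but no lines has signature $(4,1)$.
\end{proof}

The next examples resemble the spheres of \cite{PX,Heller}, in that $f$ branches at roots of unity.

\begin{theorem}\label{evenRP}
The projective plane has a planar-ended immersion with $n$ ends for every $n\ge6$.
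\end{theorem}

\begin{proof}
Put $l=n-3$, so that $d=2l+5$, and let
\[
f_0=(l-\tfrac52)+(l+\tfrac52)z^{2l},\qquad f_1=z^2\bigl((l-\tfrac12)+(l+\tfrac12)z^{2l}\bigr).
\]
Then
\[
f_0^*=z^5\bigl((l+\tfrac52)+(l-\tfrac52)z^{2l}\bigr),\qquad f_1^*=z^3\bigl((l+\tfrac12)+(l-\tfrac12)z^{2l}\bigr).
\]
These four polynomials are independent and have no common zero, so $\deg f=d$. One computes
\[
[f_0,f_0^*]=5(l^2-\tfrac{25}4)\,z^4(z^{2l}-1)^2,\qquad[f_1,f_1^*]=(l^2-\tfrac14)\,z^4(z^{2l}-1)^2.
\]
So (\ref{contact}) holds, and $\kappa>0$ because $l\ge3$.

The curve $f$ branches at $0$ and $\infty$. It also branches where $z^{2l}=1$, since $zf'=\frac d2f$ at these points. Thus $R\ge2l+2=2n-4$, and (\ref{plucker}) forces $R'=0$ and $\deg G=2n$. By Lemma \ref{kappa}, $G$ is real for the standard conjugation.

The tangent hyperplane to $\calQ$ at a point $o$ meets $G$ transversally unless $o$ lies on a tangent line of $G$. These lines sweep out an algebraic surface, which cannot contain the Zariski dense set $S^3$. Stereographic projection from a point of $S^3$ off this surface gives a null immersion $F$ with $2n$ simple poles which satisfies (\ref{reality}).
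\end{proof}

\begin{theorem}\label{fourRP}
The projective plane has no planar-ended immersion with four ends.
\end{theorem}

\begin{proof}
Suppose there is one. Its null curve $G$ is unbranched of degree $8$, so $\deg f=7$ and $R=4$. Let $\calV$ be the four-dimensional space of polynomials spanned by the components of $f$. Conjugation of $\calQ$ acts on the lines in $\calQ$, and takes the tangent line of $G$ at $z$ to that at $-1/\bar z$. Hence $\calV^*=\calV$, and the branch divisor of $f$ is antipodally invariant. Since conjugation has fixed points, any basis of $\calV$ as in Lemma \ref{kappa} must have $\kappa>0$. Rotate $\CP^1$ so that $f$ branches at $0$ and $\infty$.

If the branch order there is $2$, then by (\ref{orders}) the elements of $\calV$ have orders $0,3,4,7$ at $z=0$, and degrees $7,4,3,0$. So $\calV$ is spanned by $1,z^3,z^4,z^7$. Taking $f_0=1$ and $f_1=z^3$ gives $\kappa=-7$, a contradiction.

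Otherwise, after a further rotation, $f$ has simple branch points at $0$, $\infty$, $t$ and $-1/t$, for some $t>0$. Appendix \ref{elimination} shows that in this case too $\calV$ has a basis as in Lemma \ref{kappa}, and that $\kappa>0$ is impossible.
\end{proof}

\section{The classification}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
A flat planar-ended immersion is the plane. So the stated conditions are necessary by Theorems \ref{three} and \ref{fourRP}, together with the non-existence of spheres with five or seven ends \cite{Bryant2,Bryant3}.

For existence, spheres with $n\notin\{2,3,5,7\}$ ends are known (see \cite{Heller}), and projective planes with $n=3$ or $n\ge5$ are given by Theorems \ref{oddRP} and \ref{evenRP}. Every other closed surface has $\chi=2-2k$ or $\chi=1-2k$ with $k\ge1$. It is obtained from Theorem \ref{handles} as shown in the table, in which every starting sphere has an even number of ends, at least four.
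\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l||l|l|c}
M&n&\text{starting surface}&\text{tangency}&\text{Theorem \ref{handles}}\\ \hline
\text{orientable}&\text{even},\ \ge4&S^2,\ n\text{ ends}&\text{Theorem \ref{spherecontacts}(1)}&(1)\\
\text{orientable}&\text{odd},\ \ge5&S^2,\ n-1\text{ ends}&\text{Lemma \ref{bitangent}}&(2)\\
\text{nonorientable, $\chi$ even}&\text{even},\ \ge4&S^2,\ n\text{ ends}&\text{Theorem \ref{spherecontacts}(3)}&(1)\\
\text{nonorientable, $\chi$ even}&\text{odd},\ \ge5&S^2,\ n-1\text{ ends}&\text{Theorem \ref{spherecontacts}(2)}&(2)\\
\chi\text{ odd}&\text{odd},\ \ge3&\RP^2,\ n\text{ ends}&\text{Theorem \ref{oddRP}}&(1)\\
\chi\text{ odd}&\text{even},\ \ge4&\RP^2,\ n-1\text{ ends}&\text{Lemma \ref{bitangent}}&(2)
\end{array}
\]
These rows exhaust the remaining cases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{willmore}]
Let $\chi(M)$ be odd. Any immersion of $M$ is a $C^1$ limit of self-transverse immersions, which have triple points \cite{Banchoff}. So it has a point with at least three preimages, and the Li--Yau inequality \cite{LY} gives $W\ge12\pi$. By Theorem \ref{main}, $M$ has a planar-ended immersion with three ends, and its inversion has $W=12\pi$.
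\end{proof}

\appendix

\section{Contact curves of degree seven}\label{elimination}

Here we finish the proof of Theorem \ref{fourRP}. The elements of $\calV$ have orders $0,2,3,5$ at $z=0$, and degrees $7,5,4,2$. Since $f$ branches at $t$, there is a number $\nu\in\C$ with $th'(t)=(\frac72+\nu)h(t)$ for all $h\in\calV$. Applying this to $h=\sum h_pz^p$ and to $h^*$ gives
\begin{equation}\label{rows}
\sum_ph_p\,t^p\,(p-\tfrac72-\nu)=0,\qquad\sum_ph_p\,(-t)^{-p}\,(p-\tfrac72+\bar\nu)=0.
\end{equation}
Introduce the real numbers
\[
m=t+t^{-1},\qquad k=\frac{t-t^{-1}}m\in(-1,1),\qquad u+iv=\nu-\frac k2,\qquad H=u^2+v^2+\frac{1-k^2}4>0.
\]
For a trinomial $z^{e+7/2}(c_-z^{-1}+c_0+c_+z)$, the equations (\ref{rows}) have coefficient rows
\[
\bigl(t^{-1}(x-1),\ x,\ t(x+1)\bigr),\qquad\bigl(-t(y-1),\ y,\ -t^{-1}(y+1)\bigr),
\]
where $x=e-\nu$ and $y=e+\bar\nu$. The cross product of these rows, divided by $m$, is
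\[
\Bigl(H-(e+\tfrac12)^2+i(2e+1)v,\ \ -m\bigl(u+k(e^2-\tfrac14-H)-2ikev\bigr),\ \ (e-\tfrac12)^2-H-i(2e-1)v\Bigr).
\]
For $e=-\frac52$ and $e=-\frac12$ it equals, respectively,
\begin{align*}
(a_0,a_1,a_2)&=\bigl(H-4-4iv,\ -m(u+k(6-H)+5ikv),\ 9-H+6iv\bigr),\\
(b_0,b_1,b_2)&=\bigl(H,\ -m(u-kH+ikv),\ 1-H+2iv\bigr).
\end{align*}
Neither vector is zero, so each spans the solutions of (\ref{rows}) of its form. Now $\calV$ contains an element of degree $2$ and, by a dimension count, a nonzero element of order at least $2$ and degree at most $4$. Therefore
\[
f_0=a_0+a_1z+a_2z^2,\qquad f_1=z^2(b_0+b_1z+b_2z^2)
\]
belong to $\calV$.

The monomial $z^2$ does not satisfy both equations (\ref{rows}), so $f_0$ has order $0$ and degree $2$. Since $b_0\ne0$, the polynomial $f_1$ has order $2$. It is not a multiple of $f_0$, so it has degree $4$. Hence $f_0,f_1,f_1^*,f_0^*$ have orders $0,2,3,5$ and degrees $2,4,5,7$, and form a basis of $\calV$.

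The contact condition is a linear relation among the six brackets of this basis. Comparing terms of lowest order excludes $[f_0,f_1]$ and $[f_0,f_1^*]$ from the relation. Comparing terms of highest degree excludes $[f_1,f_0^*]$ and $[f_1^*,f_0^*]$. So the relation has the form (\ref{contact}). Suppose that $\kappa>0$.

The coefficients of $z^8$ and $z^7$ in (\ref{contact}) give
\[
5a_2\bar a_0=\kappa\,b_2\bar b_0,\qquad6a_1\bar a_0-4a_2\bar a_1=2\kappa\,b_1\bar b_0.
\]
Put $K=\kappa H/5>0$. The real and imaginary parts of the first equation are
\begin{equation}\label{first}
(9-H)(H-4)-24v^2=K(1-H),\qquad v\,(K-6-H)=0.
\end{equation}
The real part of the second is
\[
(u+k(6-H))(H-6)-24kv^2=K(u-kH).
\]
Subtracting $k$ times the first equation of (\ref{first}) from this leaves
\begin{equation}\label{second}
u\,(H-6-K)=k\,(H-K).
\end{equation}

Suppose $v\ne0$. Then $K=6+H$, so (\ref{second}) gives $u=k/2$, and hence $H=v^2+\frac14$. But (\ref{first}) now reads $18H=42+24v^2$. These are incompatible.

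Suppose $v=0$. Then $K(1-H)=(9-H)(H-4)$ with $K>0$, so $H\in(1,4)\cup(9,\infty)$. Therefore
\[
H(H-5)^2-4(H-3)^2=(H-1)(H-4)(H-9)>0.
\]
Since $H>\frac14$, we also have $u^2=H-\frac14(1-k^2)>k^2H$. It follows that
\[
u^2(H-5)^2>4k^2(H-3)^2.
\]
On the other hand, multiplying (\ref{second}) by $1-H$ and eliminating $K$ gives $u(H-5)=2k(H-3)$. This contradiction completes the proof.\qed

\end{document}
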